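\documentclass[10pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\tTT}{\tilde{\mathbb{T}}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\tT}{\tilde{\mathbf{T}}}
\newcommand{\tP}{\tilde{\mathfrak{P}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\vv}{\mathbf{v}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

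\title[Higher Eisenstein elements of all orders]{Higher Eisenstein elements of all orders and the structure of Eisenstein Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a prime and let $p\geq 2$ be a prime factor of the numerator of $\frac{N-1}{12}$. We invert Mazur's Eisenstein ideal by a combination of the Hecke operators $T_m$, $m<N/4$, whose coefficients are divisor sums of discrete logarithms. We deduce closed formulas for all the higher Eisenstein elements, and an explicit presentation of the completed Hecke algebra, including the image of every $T_m$. This gives the $p$-adic newforms congruent to the Eisenstein series, and extends the rank criteria of Merel and Lecouturier to every rank and every $p$.

For fixed $p$ and $n$, we also show that one can decide whether the rank exceeds $n$ in expected time polynomial in the number of digits of $N$.
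\end{abstract}

\maketitle

\section{Introduction and results}

Throughout, $N$ and $p$ are primes and the $p$-adic valuation $t$ of $\frac{N-1}{12}$ is positive. We allow $p=2$ and $p=3$. Let $v$ be the $p$-adic valuation of $N-1$, and choose a surjective homomorphism $\log:(\Z/N\Z)^{\times}\to\Z/p^v\Z$.

Our notation follows \cite{Lec}. The $\Z_p$-algebras generated by the Hecke operators $T_m$ on $M_2(\Gamma_0(N))$ and on $S_2(\Gamma_0(N))$ are $\tTT$ and $\TT$. The annihilator of the Eisenstein series $E=\frac{N-1}{24}+q+\cdots$ is $\tilde I\subset\tTT$, and its image in $\TT$ is $I$. The completions at $\tP=\tilde I+(p)$ and at $\mathfrak P=I+(p)$ are $\tT$ and $\T$. Mazur \cite[p.~140]{Mazur} asked about the $\Z_p$-rank $g_p$ of $\T$ and about its Newton polygon. Merel and Lecouturier settled the first two cases.

\begin{thm}[{\cite[Th\'eor\`eme 2]{Merel}, \cite[Theorem 1.2]{Lec}}]\label{thm_known}
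Assume $p\geq5$, and put $\Sigma_i=\sum_{k=1}^{(N-1)/2}k\cdot\log(k)^i$. Then $g_p>1$ if and only if $\Sigma_1\equiv0$ modulo $p$, and $g_p>2$ if and only if $\Sigma_1\equiv\Sigma_2\equiv0$ modulo $p$.
\end{thm}

Examples in \cite{Lec} show that $\Sigma_3$ does not govern the next step. Our main result replaces these criteria by a formula for the ring $\T$ itself, together with all its Hecke operators.

Choose a prime $D\nmid N(N-1)$ such that $\frac{D^2-1}{24}$ is a $p$-adic unit. It exists by Dirichlet's theorem. For $0\le i<D$, let $i'\in\{0,\dots,D-1\}$ be the residue of $-Ni$ modulo $D$. For $n>0$ prime to $N$, put
$$\delta_i(n)=\sum_{\substack{d\in\Z,\ d\mid n\\ d\equiv Ni\ (\mathrm{mod}\ D)}}\sgn(d)\cdot\log(d),$$
and put $\delta_i(n)=0$ for $n\leq0$. For $1\leq m<N/4$, let $c(m)$ be any integer such that
\begin{equation}\label{eq_c}
c(m)\equiv\frac{24D}{D^2-1}\sum_{\substack{0<i<D\\ i+i'<D}}\ \sum_{s\geq0}\delta_i\Big(Nii'-sND(D-i-i')-D^2m\Big)\pmod{p^v}.
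\end{equation}
For $m\geq N/4$ the right-hand side is zero, and we put $c(m)=0$. For instance, if $N\equiv2\pmod 3$ and $p$ is odd, we can take $D=3$, and then
$$c(m)\equiv-9\sum_{0<d\mid N-9m}\Big(\frac d3\Big)\cdot\log(d)\quad\text{for }m<\frac N9,\qquad c(m)\equiv0\quad\text{for }m>\frac N9 .$$

Let $S$ be the set of isomorphism classes of supersingular elliptic curves over $\overline{\F}_N$. Put $w_x=\frac12|\Aut(x)|$ for $x\in S$, and fix $o\in S$. For $x,y\in S$, put
$$C(x,y)=\frac12\sum_{\phi:x\to y}c(\deg\phi),\qquad K(x,y)=\frac{C(x,y)-C(x,o)-C(o,y)+C(o,o)}{N-1},$$
where $\phi$ runs through the isogenies. Define functions $\varepsilon_k$ on $S$ by $\varepsilon_0=1$ and $\varepsilon_{k+1}(y)=\sum_{x}K(x,y)\varepsilon_k(x)/w_x$. Their masses are
\begin{equation}\label{eq_z}
z_k=\sum_{x\in S}\frac{\varepsilon_k(x)}{w_x}=\sum_{x_0,\dots,x_k\in S}\frac{K(x_0,x_1)\cdots K(x_{k-1},x_k)}{w_{x_0}\cdots w_{x_k}} .
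\end{equation}
Eichler's mass formula says that $z_0=\frac{N-1}{12}$. Finally, put
$$Z(X)=\sum_{k\geq0}z_kX^k,\qquad A_m(X)=\sum_{k\geq0}\sum_{H}\varepsilon_k(o/H)\,X^k,$$
where $H$ runs through the subgroup schemes of order $m$ of the curve $o$.

\begin{thm}\label{thm_main}
The function $K$ has values in $\Z_p$, the series $Z$ and $A_m$ lie in $\Z_p[[X]]$, and $T_m\mapsto A_m(X)$ defines isomorphisms of $\Z_p$-algebras
$$\tT\xrightarrow{\sim}\Z_p[[X]]/(X\cdot Z(X)),\qquad \T\xrightarrow{\sim}\Z_p[[X]]/(Z(X)).$$
\end{thm}

\begin{corr}\label{corr_main}
\begin{enumerate}
\item The newforms over $\overline{\Q}_p$ congruent to $E$ are the series $\sum_{m\geq1}A_m(\alpha)q^m$, where $\alpha$ is a zero of $Z$ in the open unit disc. The field of coefficients is $\Q_p(\alpha)$.
\item The Newton polygon of $\T$ is the lower convex hull of the points $(k,v_p(z_k))$, $0\le k\le g_p$.
\item For every $n\geq1$, we have $g_p>n$ if and only if $z_1\equiv\dots\equiv z_n\equiv0$ modulo $p$.
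\item Assume $p\geq5$. Then $z_1\equiv\frac13\Sigma_1$ modulo $p^t$. If $r\leq t$ and $\Sigma_1\equiv 0$ modulo $p^r$, then $z_2\equiv\frac16\Sigma_2$ modulo $p^r$.
\end{enumerate}
\end{corr}

Point (iv), whose proof uses Lecouturier's computations, identifies Theorem \ref{thm_known} with the cases $n\leq 2$, $p\geq5$ of point (iii).

The sums $\Sigma_i$ have $\frac{N-1}{2}$ terms, and the sums $z_k$ are longer. Our second result shows that, for fixed $p$, these criteria can be decided exponentially faster.

\begin{thm}\label{thm_algo}
Fix $p$ and $n$. There is a probabilistic algorithm, whose output is always correct, which takes $N$ as input and computes the ring $\tT/\tP^{n}$ in expected time polynomial in $\ln N$. Given also a prime $\ell\nmid Np$, it computes the image of $T_\ell$ in expected time polynomial in $\ln(N\ell)$. In particular, one can decide whether $g_p>n$ in expected time polynomial in $\ln N$.
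\end{thm}

Calegari and Emerton \cite{CE} proved that $\tT$ is a Galois deformation ring, and expressed $g_2$ by the class number of $\Q(\sqrt{-N})$. For $p\geq5$, Wake and Wang-Erickson \cite{WWE} characterized $g_p$ and the Newton polygon by the vanishing of Massey products. On the side of explicit formulas, Lecouturier \cite{Lec} obtained partial analogues of Theorem \ref{thm_known} for $p\le3$. He also gave a criterion for $g_p>3$ in terms of Steinberg symbols, assuming a conjecture in the style of Sharifi, and pursued this approach with Wang \cite{LW}. Recently Lang, M\"uller and Palvannan \cite{LMP} reproved Theorem \ref{thm_known} by working in level $N^2$, and explained heuristically why the pattern breaks down afterwards.

Theorem \ref{thm_algo} combines the theorem of Calegari and Emerton with the method of Ivanyos, R\'onyai and Schicho \cite{IRS} for splitting a matrix algebra by lattice reduction. For $p=2$, the assertion about $g_2$ already follows from \cite{CE} and from Lagarias's algorithm for $2$-class groups \cite{Lagarias}.

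\subsection{An inverse of the Eisenstein ideal}
We now explain the proof of Theorem \ref{thm_main}. For a prime $\ell\neq N$, put $\eta_\ell=T_\ell-\ell-1$. Mazur proved that $\TT/I=\Z/p^t\Z$, and that there is an isomorphism $\omega:I/I^2\to\Z/p^t\Z$ with $\omega(\eta_\ell)=\frac{\ell-1}{2}\log(\ell)$ for odd $\ell$ \cite[II.9.7, II.18.9, II.18.10]{Mazur}. So it is easy to multiply by a generator of $I\T$. The difficulty is to divide by one, without creating denominators at the other maximal ideals of $\TT$. This is done by the operator
$$\theta=\frac1{N-1}\sum_{m<N/4}c(m)\,T_m\in\TT\otimes\Q .$$

\begin{thm}\label{thm_theta}
We have $\theta\cdot I\subset\TT$. There is a unit $u\in\Z_p^{\times}$ such that $\theta\eta\equiv u\cdot\omega(\eta)$ modulo $I$ for all $\eta\in I$. We can take $u=1$ if $p$ is odd, and $u\equiv1$ modulo $2^{t-1}$ if $p=2$.
\end{thm}

We prove this by showing that $\sum c(m)q^{-m}$ is the principal part of a modular function modulo $p^v$ on $X_1(N)$ which the diamond operators translate by constants. For $p\geq5$, such a function represents a multiple of the Shimura class in $H^1(X_0(N),\OO/p^t)$, which comes from \cite{Mazur} and is central in \cite{DHRV}. The use of principal parts to obtain relations between Fourier coefficients goes back at least to Siegel \cite{Siegel}.

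\subsection{Higher Eisenstein elements}
Let $M$ be a $\tTT$-module, finite and free over $\Z_p$, such that $M\otimes_{\tTT}\tT$ is free of rank one. Let $1\leq r\leq t$. The \emph{higher Eisenstein elements} of $M/p^rM$ form a sequence $e_0,\dots,e_{n(r,p)}$ of maximal length such that $e_0$ is non-zero modulo $p$ and, with $e_{-1}=0$,
\begin{equation}\label{eq_higher}
\eta\cdot e_k\equiv\omega(\eta)\cdot e_{k-1}\pmod{\Z e_0+\dots+\Z e_{k-2}}\qquad\text{for all }\eta\in\tilde I
\end{equation}
\cite[Theorem 2.1]{Lec}. Lecouturier proved his criterion by computing some of the $e_k$ with $k\le2$. We obtain all of them, in every such module.

\begin{thm}\label{thm_higher}
Let $\xi\in M$ generate $M\otimes_{\tTT}\tT$, and let $\xi=\xi^{E}+\xi^0$ be its decomposition in $M\otimes\Q$ into an Eisenstein part and a cuspidal part. For all $k\geq 0$, the element
$$\tilde e_k=z_k\cdot\xi^{E}-\sum_{j=1}^kz_{k-j}\cdot\theta^j\xi^0$$
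lies in $M$. The integer $n(r,p)$ is the least $k$ such that $z_k\not\equiv0$ modulo $p^r$. The elements $u^{-k}\tilde e_k$, for $0\leq k\leq n(r,p)$, reduce to the higher Eisenstein elements of $M/p^rM$.
\end{thm}

We spell this out in \S\ref{section_formalism} for the four modules of \cite{Lec}. In the supersingular module, $\tilde e_k$ is the divisor $\sum_x\varepsilon_k(x)[x]/w_x$, so \eqref{eq_z} is a higher Eichler formula of order $k$.

Our results have two limitations. The running time in Theorem \ref{thm_algo} is not claimed to be polynomial in $p$ or $n$. We also prove nothing about the distribution of $g_p$ as $N$ varies, for which \cite{WWE} suggests a law, nor about its unboundedness.

\section{A modular function attached to the Shimura covering}\label{section_function}

We write $\ee(z)=e^{2\pi\sqrt{-1}z}$ and $q=\ee(\tau)$. The upper left entry of $\gamma\in\Gamma_0(N)$ is denoted by $\alpha(\gamma)$.

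\subsection{Integral models}
Let $R\subset\C$ be the localization of $\Z[\ee(\frac1{ND})]$ at a prime above $p$. Since $p\nmid ND$, it is a discrete valuation ring with uniformizer $p$. Let $\Gamma$ be one of the groups
$$\Gamma'=\Gamma_1(N)\cap\Gamma(D)\ \subset\ \Gamma_1(N)\ \subset\ \Gamma_0(N).$$
We use the following standard facts \cite{DR, KM}. The compact modular curve $X_\Gamma$ has a smooth proper model over $R$ with geometrically connected fibres, on which $\Gamma_0(N)$ acts. The cusps are disjoint sections. For two such groups $\Gamma\subset\tilde\Gamma$, the map $X_\Gamma\to X_{\tilde\Gamma}$ is finite. Away from $j=0,1728,\infty$ it is an \'etale Galois covering with group $\pm\tilde\Gamma/\pm\Gamma$.

Let $\OO_\Gamma$ be the ring of the affine curve obtained by removing the cusps above $\infty\in X_0(N)$. By the $q$-expansion principle, it consists of the modular functions for $\Gamma$ which are holomorphic on the upper half-plane and at the cusps above $0$, and whose expansion at $\infty$ has coefficients in $R$.

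\begin{lem}\label{lem_descent}
If $f\in\OO_\Gamma$ is invariant under $\tilde\Gamma$ modulo $p^k$, then $f\in\OO_{\tilde\Gamma}+p^k\OO_\Gamma$.
\end{lem}
\begin{proof}
By Galois theory, the reduction of $f$ modulo $p$ is a rational function on the special fibre of $X_{\tilde\Gamma}$. Its poles lie above $\infty$ and this fibre is smooth, so it belongs to $\OO_{\tilde\Gamma}/p$. Thus $f=f_0+pf_1$ with $f_0\in\OO_{\tilde\Gamma}$. The function $f_1$ is invariant modulo $p^{k-1}$, and we conclude by induction.
\end{proof}

The aim of this section is the following result.

\begin{prop}\label{prop_Psi}
There is $\Psi\in\OO_{\Gamma_1(N)}$ such that, modulo $p^v$,
$$\Psi\circ\gamma\equiv\Psi+12\log(\alpha(\gamma))\quad\text{for all }\gamma\in\Gamma_0(N),\qquad\text{and}\qquad\Psi\equiv\sum_{m\geq1}c(m)q^{-m}+O(1).$$
\end{prop}

\subsection{A family of modular units}
Let $\Lambda\subset\C$ be a lattice and let $P\in\frac1D\Lambda/\Lambda$ be non-zero. Since $D\nmid N(N-1)$, the points $0$, $-P$ and $(N-1)P$ are distinct. There is a unique elliptic function with divisor $D\cdot[(N-1)P]-D\cdot[-P]$ and value $1$ at $0$. Let $\Phi_P(z;\Lambda)$ be its meromorphic $D$th root on $\C$ with value $1$ at $0$. Translations by $\Lambda$ multiply $\Phi_P$ by $D$th roots of unity, so $\Phi_P$ is $D\Lambda$-periodic. It does not change when $P$, $z$ and $\Lambda$ are multiplied by the same scalar.

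Suppose that $\Lambda=\Z\sigma+\Z$ with $\sigma$ in the upper half-plane, and put $Q=\ee(\sigma)$. Define
$$\Pi(Y)=(1-Y)\prod_{n\geq1}(1-Q^nY)(1-Q^n/Y),\qquad\kappa(Y,Y')=\frac{\Pi(YY')\prod_{n\geq1}(1-Q^n)^2}{\Pi(Y)\,\Pi(Y')} .$$
Kronecker's identity \cite[Chapter VIII]{Weil} states that
\begin{equation}\label{eq_Kronecker}
\kappa(Y,Y')=\sum_{k\in\Z}\frac{Y'^{\,k}}{1-Q^kY}\qquad\text{if }|Q|<|Y'|<1 .
\end{equation}
Represent $P$ by $\frac{i\sigma+j}{D}$ and $-NP$ by $\frac{i'\sigma+j'}{D}$, with $0\leq i,j<D$. Put $Y=\ee(\frac{i\sigma+j}D)$ and $Y'=\ee(\frac{i'\sigma+j'}D)$. Then
\begin{equation}\label{eq_product}
\Phi_P(z;\Lambda)=\ee\Big(\frac{i'z}{D}\Big)\cdot\frac{\kappa(\ee(z)Y,Y')}{\kappa(Y,Y')}=\ee\Big(\frac{i'z}{D}\Big)\cdot\frac{\Pi(\ee(z)YY')\,\Pi(Y)}{\Pi(\ee(z)Y)\,\Pi(YY')} .
\end{equation}
Indeed, the right-hand side has the correct zeros, poles and value at $0$. The translations by $1$ and $\sigma$ multiply it by $\ee(i'/D)$ and $\ee(-j'/D)$, so its $D$th power is elliptic.

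For a non-zero row vector $\vv=(i,j)\in\F_D^2$ and $a\in(\Z/N\Z)^{\times}$, choose $b\in\Z$ with $D^2b\equiv a$ modulo $N$, and put
$$\varphi_{\vv,a}(\tau)=\Phi_{(iN\tau+j)/D}\big(Db\tau;\ \Z N\tau+\Z\big).$$
By periodicity, this does not depend on $b$. For $\gamma=\left(\begin{smallmatrix}\alpha&\beta\\Nc&\delta\end{smallmatrix}\right)\in\Gamma_0(N)$, put $\gamma'=\left(\begin{smallmatrix}\alpha&N\beta\\c&\delta\end{smallmatrix}\right)$.

\begin{lem}\label{lem_phi}
\begin{enumerate}
\item For $\gamma\in\Gamma_0(N)$, we have $\varphi_{\vv,a}\circ\gamma=\varphi_{\vv\gamma',\,a\alpha(\gamma)}$.
\item We have $\varphi_{\vv,a}\in\OO_{\Gamma'}$.
\item For every $\vv$, we have $\sum_{a\in(\Z/N\Z)^{\times}}\varphi_{\vv,a}=-1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Replace $\tau$ by $\gamma\tau$ and multiply the three arguments of $\Phi$ by $Nc\tau+\delta$. The lattice becomes $\Z N\tau+\Z$ again, the vector $\vv$ becomes $\vv\gamma'$, and the point $Db\tau$ becomes $Db\alpha\tau+Db\beta$.

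(ii) By (i), $\varphi_{\vv,a}$ is invariant under $\Gamma'$. It is holomorphic on the upper half-plane, because $Db\tau$ has order $N$ modulo the lattice. Apply \eqref{eq_product} with $\sigma=N\tau$. Each factor of the four products has the form $1-\zeta q^{k/D}$ with $\zeta^D=1$ and $(\zeta,k)\neq(1,0)$, so it is a unit of $R((q^{1/D}))$. Hence the expansion at $\infty$ has coefficients in $R$.

By (i), it remains to check that all these functions are holomorphic at the cusp $0$. We have $\varphi_{\vv,a}(-\frac1{N\tau})=\Phi_P(-\frac{Db}N;\Z\tau+\Z)$ with $P=\frac{j\tau-i}{D}$. In \eqref{eq_product}, $\ee(z)$ is now a root of unity. So the numerator and the denominator, which are non-zero, have the same order in $q$.

(iii) Fix $\tau$, and put $\Lambda=\Z N\tau+\Z$ and $\Lambda'=\Z\tau+\Z=\Lambda+\Z D\tau$. We must show that
$$f(z)=\sum_{b\in\Z/N\Z}\Phi_P(z+Db\tau;\Lambda)$$
vanishes at $0$. The function $f$ has period $D\tau$, and the same multipliers under $\Lambda$ as $\Phi_P$. Thus $f^D$ is elliptic for $\Lambda'$, and $f/\Phi_P$ is elliptic for $\Lambda$. The poles of $f$ are simple and form the set $-P+\Lambda'$. So its zeros are simple and form a single class $z_0+\Lambda'$. Abel's theorem for $f^D$ gives $D(z_0+P)\in\Lambda'$, hence $Dz_0\in\Lambda'$. For $f/\Phi_P$ it gives $N(z_0+P)-NP\in\Lambda$, hence $Nz_0\in\Lambda'$. Therefore $z_0\in\Lambda'$.
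\end{proof}

\subsection{The principal part}
Lift the values of $\log$ to $\Z$, and put $\psi_{\vv}=\sum_a\log(a)\cdot\varphi_{\vv,a}\in\OO_{\Gamma'}$.

\begin{lem}\label{lem_principal}
The functions $\psi_{(0,j)}$ have no pole at $\infty$. If $i>0$ and $i+i'<D$, then
$$\sum_{j\in\F_D}\psi_{(i,j)}\equiv D\sum_{m\geq1}\sum_{s\geq0}\delta_i\big(Nii'-sND(D-i-i')-D^2m\big)\,q^{-m}+O(1)\pmod{p^v}.$$
\end{lem}
\begin{proof}
We use \eqref{eq_product} with $Q=q^N$ and $z=Db\tau$. If $i=0$, then $i'=0$ and $Y$, $Y'$ are roots of unity. So $\varphi_{(0,j),a}$ has order $0$ in $q$.

Let $i>0$ and $i+i'<D$. By Lemma \ref{lem_phi} (i), the translation $\tau\mapsto\tau+1$ permutes the functions $\varphi_{(i,j),a}$, $j\in\F_D$, cyclically. Their sum is therefore $D$ times the part of $\varphi_{(i,0),a}$ with integral exponents. For $j=0$ we have $Y=q^{Ni/D}$ and $Y'=q^{Ni'/D}$.

We have $Q^k\ee(z)Y=q^{d/D}$, where $d=Ni+D^2b+NDk$. As $k$ varies, $d$ runs through the integers such that $d\equiv Ni$ modulo $D$ and $d\equiv a$ modulo $N$. In \eqref{eq_Kronecker}, expand $(1-q^{d/D})^{-1}$ as $\sum_{l\geq0}q^{dl/D}$ if $d>0$, and as $-\sum_{l<0}q^{dl/D}$ if $d<0$. With $d'=i'+Dl$, this gives
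$$\ee\Big(\frac{i'z}D\Big)\,\kappa(\ee(z)Y,Y')=\sum_{d,d'}\sgn(d)\,q^{(dd'-Nii')/D^2},$$
where $d$ is as above, $d'\equiv i'$ modulo $D$ and $dd'>0$. Since $i+i'<D$, the product defining $\kappa$ gives
$$\frac1{\kappa(Y,Y')}=\frac{1+O(q^{N\min(i,i')/D})}{1-q^{N(D-i-i')/D}} .$$
We have $\min(i,i')/D>ii'/D^2$, so the error term does not contribute to the principal part. Hence the coefficient of $q^{-m}$ in $\varphi_{(i,0),a}$ is the sum of $\sgn(d)$ over the triples $(d,d',s)$ with $s\geq0$ and
$$dd'=Nii'-sND(D-i-i')-D^2m .$$
In this equation, the congruence on $d'$ follows from $d\equiv Ni$ modulo $D$. If the right-hand side is positive, then $m<N/4$, so it is prime to $N$. We conclude by multiplying by $\log(a)$ and summing over $a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_Psi}]
All congruences are modulo $p^v$. Lemma \ref{lem_phi} (i) and (iii) give
$$\psi_{\vv}\circ\gamma\equiv\psi_{\vv\gamma'}+\log(\alpha(\gamma)).$$
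Taking $\gamma=-1$, we get $\psi_{\vv}\equiv\psi_{-\vv}+\log(-1)$.

Let $\mathcal H$ consist of the vectors $(i,j)$ with $i>0$ and $i+i'<D$, and of the vectors $(0,j)$ with $0<j<D/2$. For $i>0$ we have $(D-i)'=D-i'$, and $i+i'\neq D$ because $D\nmid N-1$. So $\mathcal H$ contains exactly one element of each pair $\pm\vv$.

For $g\in\SL_2(\F_D)$, let $\mu(g)\in\Z/2\Z$ be the parity of the number of $\vv\in\mathcal H$ with $\vv g\notin\mathcal H$. As in Gauss's lemma, $\mu$ is a homomorphism. It is trivial, because $\SL_2(\F_D)$ is generated by elements of odd order $D$. Since $2\log(-1)=0$, the function $\psi=\sum_{\vv\in\mathcal H}\psi_{\vv}$ satisfies
$$\psi\circ\gamma\equiv\psi+\frac{D^2-1}{2}\log(\alpha(\gamma)).$$
In particular $\psi$ is invariant under $\Gamma_1(N)$ modulo $p^v$. By Lemma \ref{lem_descent}, there is $\Psi\in\OO_{\Gamma_1(N)}$ with $\Psi\equiv\frac{24}{D^2-1}\psi$. Its principal part is given by Lemma \ref{lem_principal} and \eqref{eq_c}.
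\end{proof}

\section{The inverse of the Eisenstein ideal}

In this section we prove Theorem \ref{thm_theta}. Let $\hat R$ be the completion of $R$. For $f=\sum_na_n(f)q^n\in R((q))$, put
$$[f]=\sum_{m\geq1}a_{-m}(f)\,T_m\in\tTT\otimes_{\Z_p}\hat R .$$

\begin{lem}\label{lem_residue}
Let $h\in\OO_{\Gamma_0(N)}$, and let $h(0)$ be its value at the cusp $0$. Then $[h]$ kills the cusp forms, and acts on $E$ by $\frac{N-1}{24}\,(h(0)-a_0(h))$.
\end{lem}
\begin{proof}
Let $f\in M_2(\Gamma_0(N))$. The differential $f\frac{dq}q$ on $X_0(N)$ has at most simple poles, at $\infty$ and $0$, with residues $a_0(f)$ and $-a_0(f)$. The residue theorem for $hf\frac{dq}q$ gives
$$\sum_{m\geq1}a_{-m}(h)\,a_m(f)=(h(0)-a_0(h))\,a_0(f).$$
Apply this to a basis of normalized eigenforms.
\end{proof}

\begin{lem}\label{lem_eta}
For every prime $\ell\neq N$, we have $\theta\eta_\ell\in\TT$. If $\ell$ is odd, then $\theta\eta_\ell\equiv\frac{\ell-1}2\log(\ell)$ modulo $I+\frac{N-1}{24}\TT$.
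\end{lem}
\begin{proof}
Choose $\sigma_\ell\in\Gamma_0(N)$ with lower right entry $\ell$. Consider the Hecke operator of weight $0$
$$(\mathcal T_\ell f)(\tau)=\sum_{j=0}^{\ell-1}f\Big(\frac{\tau+j}\ell\Big)+(f\circ\sigma_\ell)(\ell\tau).$$
It preserves $\OO_{\Gamma_1(N)}$, commutes with the action of $\Gamma_0(N)$, and multiplies constants by $\ell+1$. So $(\mathcal T_\ell-\ell-1)\Psi$ is invariant under $\Gamma_0(N)$ modulo $p^v$. By Lemma \ref{lem_descent}, it is congruent modulo $p^v$ to some $h\in\OO_{\Gamma_0(N)}$.

We have $\Psi\circ\sigma_\ell\equiv\Psi-12\log(\ell)$. Put $\Theta=\sum_mc(m)T_m\in\tTT$. Using $T_\ell T_m=T_{m\ell}+\ell\,T_{m/\ell}$, we read off from the $q$-expansion that
$$[h]\equiv\eta_\ell\Theta,\qquad a_0(h)\equiv-12\log(\ell)\pmod{p^v}.$$
For $0<j<\ell$, the cusp $j/\ell$ is the image of $0$ by a matrix of $\Gamma_0(N)$ with lower right entry $\ell$. Hence $(\mathcal T_\ell\Psi)(0)=\Psi(0)+\ell\cdot(\Psi\circ\sigma_\ell)(0)$, and
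$$h(0)\equiv-12\,\ell\log(\ell)\pmod{p^v}.$$

The operator $\frac1{N-1}(\eta_\ell\Theta-[h])$ lies in $\tTT\otimes\hat R$. By Lemma \ref{lem_residue}, it acts on the cusp forms by $\theta\eta_\ell$, and on $E$ by
$$\frac{a_0(h)-h(0)}{24}\equiv\frac{\ell-1}{2}\log(\ell)\pmod{\tfrac{N-1}{24}\hat R}.$$
An element of $\tTT\otimes\hat R$ is congruent modulo $\tilde I\otimes\hat R$ to its eigenvalue on $E$. The lemma follows, since $\hat R$ is faithfully flat over $\Z_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_theta}]
Let $\mathfrak m$ be a maximal ideal of $\TT$ containing all the $\eta_\ell$. We claim that $T_N\equiv1$ modulo $\mathfrak m$, so that $\mathfrak m=\mathfrak P$. If $p=2$, this follows from $T_N^2=1$. If $p$ is odd, the semisimple Galois representation attached to $\mathfrak m$ is the sum of the trivial and the cyclotomic characters. The class of $T_N$ is an eigenvalue of the Frobenius at $N$ on it \cite[Theorem 3.1]{DDT}, and $N\equiv1$ modulo $p$. This proves the claim.

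By Lemma \ref{lem_eta}, $\theta$ is therefore integral at every maximal ideal other than $\mathfrak P$. Choose an odd prime $\ell\equiv-1\pmod{2p}$ which is a primitive root modulo $N$. Then $\omega(\eta_\ell)$ is a unit, so $I\T=\eta_\ell\T$ by Nakayama's lemma. Hence $\theta I\subset\TT$.

Multiplication by $\theta$ induces a homomorphism $I/I^2\to\TT/I$, which equals $u\cdot\omega$ for some $u\in\Z_p$. Lemma \ref{lem_eta} gives $u\equiv1$ modulo $p^t$ if $p$ is odd, and modulo $2^{t-1}$ if $p=2$.

It remains to see that $u$ is a unit when $p^t=2$, in which case $p^v=8$. If it is not, then $\theta\eta_\ell\in\eta_\ell\T$, so $\theta\in\TT$. Thus $\sum_mc(m)a_m(f)\in8R$ for every cusp form $f$ with coefficients in $R$. By Serre duality, the class of $\sum c(m)q^{-m}$ in
$$H^1(X_0(N)_R,\OO)=R((q))/(R[[q]]+\OO_{\Gamma_0(N)})$$
is divisible by $8$. So there is $h\in\OO_{\Gamma_0(N)}$ such that $\Psi-h$ has no pole at $\infty$ modulo $8$. The group $\Gamma_0(N)$ permutes the cusps above $\infty$ transitively, and translates $\Psi-h$ by constants modulo $8$. Hence $\Psi-h$ is regular on $X_1(N)_{R/8}$, and so it is constant. This forces $12\log\equiv0$ modulo $8$, which contradicts the surjectivity of $\log$.
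\end{proof}

\section{The generating series of the higher Eisenstein elements}\label{section_formalism}

\subsection{Algebraic setting}
Write $\tTT=\tT\times\TT'$, so that $\TT=\T\times\TT'$ and $I=I\T\times\TT'$. By Theorem \ref{thm_theta}, the second component of $\theta$ lies in $\TT'$, and the first one is the inverse of a generator $\varpi$ of $I\T$. The map $\tilde I\to I$ is bijective, so we may view $\varpi$ as a generator of $\tilde I\tT$. By Nakayama's lemma, $\tT=\Z_p[\varpi]$. Let $W$ be the characteristic polynomial of $\varpi$ on $\T$. It is distinguished of degree $g_p$, and $\varpi\mapsto X$ gives
\begin{equation}\label{eq_W}
\T=\Z_p[[X]]/(W),\qquad\tT=\Z_p[[X]]/(XW).
\end{equation}
Since $\TT/I=\Z/p^t\Z$, we have $v_p(W(0))=t$.

Let $1_E\in\tTT\otimes\Q$ be the idempotent of the Eisenstein series. We extend $\theta$ by zero on $E$, and put
$$G(X)=1_E-\sum_{k\geq1}\theta^kX^k\in(\tTT\otimes\Q)[[X]] .$$

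\begin{prop}\label{prop_series}
Let $\lambda:\tTT\to\Z_p$ be a linear form whose extension to $\tTT\otimes\Q$ satisfies $\lambda(1_E)=\frac{12}{N-1}$. Put $Z_\lambda=1/\lambda(G)$ and $\mathcal E=Z_\lambda\cdot G$.
\begin{enumerate}
\item The series $Z_\lambda/W$ is a unit of $\Z_p[[X]]$, and $\mathcal E\in\tTT[[X]]$.
\item Let $T\in\tTT$ have image $h(\varpi)$ in $\tT$, where $h\in\Z_p[X]$. Then $T\mathcal E\equiv h(X)\mathcal E$ modulo $XW\cdot\tTT[[X]]$, and $\lambda(T\mathcal E)\equiv h(X)$ modulo $XW$.
\end{enumerate}
\end{prop}
\begin{proof}
The component of $WG$ in $(\TT'\otimes\Q)[[X]]$ lies in $XW\cdot\TT'[[X]]$. In $(\tT\otimes\Q)[[X]]$ we have
\begin{equation}\label{eq_resolvent}
(X-\varpi)\,G=X .
\end{equation}
Indeed, $\varpi=0$ and $G=1$ on the Eisenstein factor, while $\theta=\varpi^{-1}$ on the cuspidal factor. So the component of $WG$ in $(\tT\otimes\Q)[[X]]$ is the polynomial
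$$\frac{XW(X)-\varpi W(\varpi)}{X-\varpi}\in\tT[X].$$
Thus $WG\in\tTT[[X]]$. The series $U=\lambda(WG)$ is integral, and its constant term $\frac{12}{N-1}W(0)$ is a unit. Since $Z_\lambda=W/U$ and $\mathcal E=WG/U$, this proves (i).

The first congruence of (ii) holds on $\TT'$ because $\mathcal E$ is divisible by $XW$ there. It holds on $\tT$ because $X-\varpi$ divides $h(X)-h(\varpi)$, and $(X-\varpi)\mathcal E=XW/U$ by \eqref{eq_resolvent}. The second congruence follows, since $\lambda(\mathcal E)=1$.
\end{proof}

\subsection{The supersingular module}
Let $M=\Z_p[S]$, with $T_m[x]=\sum_H[x/H]$, the sum being over the subgroup schemes of order $m$. The pairing defined by $[x]\bullet[x]=w_x$ and $[x]\bullet[y]=0$ for $x\neq y$ is symmetric and $\tTT$-equivariant. The integer $T_m[x]\bullet[y]$ is half the number of isogenies $x\to y$ of degree $m$. The cuspidal part of $M$ is the group $M^0$ of divisors of degree zero, and
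\begin{equation}\label{eq_Eichler}
1_E\,[o]=\frac{12}{N-1}\sum_{x\in S}\frac{[x]}{w_x} .
\end{equation}
The module $M\otimes_{\tTT}\tT$ is free of rank one \cite[Theorem 0.5]{Emerton}, and $M^0=\tilde IM$ \cite[Lemma 2.4]{Lec}.

\begin{proof}[Proof of Theorem \ref{thm_main}]
By definition,
$$K(x,y)=\theta([x]-[o])\bullet([y]-[o]).$$
Since $M^0=\tilde IM$ and $\theta I\subset\TT$, we have $\theta M^0\bullet M^0\subset M\bullet M^0\subset\Z_p$. So $K$ is integral.

From now on we take $\lambda(T)=T[o]\bullet[o]$. By \eqref{eq_Eichler}, Proposition \ref{prop_series} applies. Write $\mathcal E=\sum_k\mathcal E_kX^k$, and define functions $\varepsilon'_k:S\to\Z_p$ by $\varepsilon'_k(x)=\mathcal E_k[o]\bullet[x]$. Thus $\mathcal E_k[o]=\sum_x\varepsilon'_k(x)[x]/w_x$. Let $z'_k$ be the degree of this divisor. Since $1_E\mathcal E=Z_\lambda1_E$, we have $Z_\lambda=\sum_kz'_kX^k$.

We have $\mathcal E_0=\frac{N-1}{12}1_E$, so $\varepsilon'_0=1$. Since $\lambda(\mathcal E)=1$, we have $\varepsilon'_k(o)=0$ for $k\geq1$. The definition of $G$ gives $(1-1_E)\mathcal E=X\theta(\mathcal E-Z_\lambda)$. Therefore
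$$(1-1_E)\,\mathcal E_{k+1}[o]=\theta\big(\mathcal E_k[o]-z'_k[o]\big)=\sum_{x\in S}\frac{\varepsilon'_k(x)}{w_x}\,\theta([x]-[o]).$$
Pairing with $[y]-[o]$, we get $\varepsilon'_{k+1}(y)=\sum_xK(x,y)\varepsilon'_k(x)/w_x$. Hence $\varepsilon'_k=\varepsilon_k$ for all $k$. It follows that $Z_\lambda=Z$, and that
$$\lambda(T_m\mathcal E)=\mathcal E[o]\bullet T_m[o]=A_m(X).$$
By Proposition \ref{prop_series}, $Z$ is a unit multiple of $W$, and the isomorphisms \eqref{eq_W} send $T_m$ to $A_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_higher}]
Here $M$ is any module as in the statement. We have $\tilde e_k=\mathcal E_k\xi$, so $\tilde e_k\in M$. Since $\lambda(\mathcal E_0)=1$, the element $\mathcal E_0\in\tT$ is not divisible by $p$. Hence $\tilde e_0\notin pM$.

Let $n$ be the order of vanishing of $Z$, or of $W$, modulo $p^r$. Let $J$ be the ideal $(X)$ of $(\Z/p^r\Z)[X]/(XW)$. By \cite[Theorem 2.1 d)]{Lec}, $n(r,p)$ is the largest $k$ such that $J^k/J^{k+1}$ has order $p^r$. This holds for $k\leq n$, because $X^{k+1}$ divides $XW$. For $k>n$, the relation $X^{k-n}W=0$ shows that $J^k/J^{k+1}$ is killed by the coefficient of $X^n$ in $W$, which is non-zero modulo $p^r$. Thus $n(r,p)=n$.

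Let $\eta\in\tilde I$. Its image in $\tT$ is $h(\varpi)$ for some polynomial $h=h_1X+h_2X^2+\cdots$. We have $\theta\eta\equiv h_1$ modulo $I$, so $h_1\equiv u\cdot\omega(\eta)$ modulo $p^t$. Since $XW\equiv0$ modulo $(p^r,X^{n+1})$, Proposition \ref{prop_series} (ii) gives
$$\eta\cdot\tilde e_k\equiv h_1\tilde e_{k-1}+h_2\tilde e_{k-2}+\dots+h_k\tilde e_0\pmod{p^rM}\qquad\text{for }k\leq n .$$
This is \eqref{eq_higher} for the elements $u^{-k}\tilde e_k$.
\end{proof}

\subsection{Modular forms and modular symbols}
In the supersingular module we took $\xi=[o]$. In the three other modules of \cite{Lec}, the following choices give the normalization of $\tilde e_0$ used there (see \cite[Proposition 6.1]{Lec} for modular symbols).

For modular forms, take $\xi=\frac12\sum_{\phi\in\End(o)}q^{\deg\phi}$. We have $a_1(T\xi)=\lambda(T)$. So the lifts $\tilde f_k=\mathcal E_k\xi$ of the higher Eisenstein series satisfy
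$$\sum_{k\geq0}\tilde f_kX^k=\frac12Z(X)+\sum_{m\geq1}A_m(X)\,q^m .$$

For even modular symbols, take $\xi=\{\infty,0\}$. Then $\xi^E=\frac{12}{N-1}\tilde m_0^+$, where $\tilde m_0^+$ is Merel's Eisenstein element. Both $\tilde m_0^+$ and the action of $T_m$ are explicit in terms of Manin symbols. So Theorem \ref{thm_higher} expresses every $m_k^+$ in terms of Manin symbols. This was left open in \cite{Lec} for $k\geq2$.

For odd modular symbols, take any $\xi$ whose intersection product with $\tilde m_0^+$ satisfies $\tilde m_0^+\bullet\xi=1$.

\subsection{Comparison}
\begin{proof}[Proof of Corollary \ref{corr_main}]
The newforms congruent to $E$ correspond to the homomorphisms $\T\to\overline{\Q}_p$, so (i) follows from Theorem \ref{thm_main}. Points (ii) and (iii) hold because $Z$ is a unit multiple of the distinguished polynomial $W$.

For (iv), we work in the supersingular module, where $e_0\bullet e_k$ is the degree of $e_k$. For $k\le n(r,p)$, this pairing does not depend on the choice of $e_k$, and by Theorem \ref{thm_higher} it equals $z_k$ modulo $p^r$. For $p\geq5$, Lecouturier shows that $e_0\bullet e_1=\frac13\Sigma_1$ in $\Z/p^r\Z$, and that $e_0\bullet e_2=\frac16\Sigma_2$ when $\Sigma_1\equiv0$ modulo $p^r$ \cite[\S\S6.1--6.3]{Lec}.
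\end{proof}

\section{Connection with Galois deformations: a polynomial-time criterion}

In this section we prove Theorem \ref{thm_algo}. The prime $p$ is fixed, and $F=\Q(\ee(\frac1{2p}))$. The word \emph{bounded} and the symbol $\ll$ refer to bounds independent of $N$. We say that a computation is \emph{fast} if it takes expected time polynomial in the size of its input.

We use the following known fast computations.
\begin{itemize}
\item Linear algebra over $\Z$, lattice reduction, factorization of polynomials over number fields and finite fields, and decomposition of a given prime in a ring of integers \cite{Lenstra}.
\item The ring of integers of a number field, given a list of primes containing the ramified ones \cite{BL}.
\item A maximal order containing a given order of a semisimple $\Q$-algebra, given the primes dividing the discriminant of that order \cite{IR}.
\end{itemize}
We never have to factor an integer.

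\subsection{Splitting a crossed product}
Let $L/F$ be a Galois extension of bounded degree, unramified outside $Np$, with group $\Delta$. Let $f:\Delta^2\to\mu_p$ be a normalized $2$-cocycle. The next lemma adapts the method of \cite{IRS}, in the form given in \cite{ILR}.

\begin{lem}\label{lem_split}
There is a fast algorithm which finds $\xi:\Delta\to L^{\times}$ such that $\xi_g\cdot g(\xi_h)=f(g,h)\,\xi_{gh}$ for all $g,h$, or shows that there is none.
\end{lem}
\begin{proof}
Let $B=\bigoplus_gL\,b_g$ be the crossed product, where $b_gx=g(x)b_g$ and $b_gb_h=f(g,h)b_{gh}$. A solution exists if and only if $B$ is a matrix algebra over $F$. If $\beta\in B$ has rank one, then $B\beta=L\beta$, and the equations $b_g\beta=\xi_g\beta$ define a solution. So we look for an element of rank one.

The discriminant of the order $\bigoplus_g\OO_Lb_g$ is supported on $Np$. Compute a maximal order $\mathcal B$ containing it. Equip $B$ with the Euclidean norm
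$$\Big\|\sum_gx_gb_g\Big\|^2=\sum_g\ \sum_{\iota:L\to\C}|\iota(x_g)|^2 .$$
We claim that, if $B$ is split, then for every non-zero $x\in\mathcal B$ there is $\beta\in\mathcal B$ of rank one with $\|\beta\|\ll\|x\|$.

Indeed, write $B=\End_F(V)$ and $\mathcal B=\End_{\OO_F}(\mathcal V)$ for a lattice $\mathcal V\subset V$. Each infinite place of $F$ is given by a complex embedding $\iota$, which we extend to $L$. Then $V\otimes_{F,\iota}\C$ is isomorphic to the simple module $B\otimes_{L,\iota}\C$. We declare the basis $(b_h\otimes1)$ orthonormal. In this basis $L$ acts diagonally, and the $b_g$ act by unitary monomial matrices. This defines a metric on $V\otimes_{\Q}\mathbf R$, and $\|\cdot\|$ is a constant multiple of the associated Hilbert--Schmidt norm.

Give $\mathcal V'=\mathcal V/\ker(x)$ the quotient metric and $\mathcal V''=x\mathcal V$ the induced metric. These lattices have the same rank $s$ over $\Z$, and $\vol(\mathcal V'')\ll\|x\|^s\vol(\mathcal V')$. By Minkowski's theorem, there is a non-zero $y\in\mathcal V''$ with $\|y\|\ll\vol(\mathcal V'')^{1/s}$. Likewise there is a non-zero linear form $\mathcal V'\to\Z$ of norm $\ll\vol(\mathcal V')^{-1/s}$. Write it as the trace of an $\OO_F$-linear form, and multiply the latter by the discriminant of $F$. We get a non-zero $\OO_F$-linear map $\phi:\mathcal V'\to\OO_F$ satisfying the same estimate. The endomorphism $\beta=\phi(\cdot)\,y$ proves the claim.

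Now compute a reduced basis of $\mathcal B$ for a rational quadratic form within a factor $2$ of $\|\cdot\|^2$. Apply the claim to a shortest vector $x$. It shows that, if $B$ is split, some element of rank one has bounded coordinates in this basis. We find it, or conclude that $B$ is not split, after a bounded number of trials.
\end{proof}

\begin{prop}\label{prop_fields}
Fix $k$. The number of Galois extensions of $F$ of degree $p^k$ unramified outside $Np$ is bounded. There is a fast algorithm which lists them, given $N$.
\end{prop}
\begin{proof}
For any fractional ideal $\mathfrak a$ of $F$, lattice reduction finds a non-zero $a\in\mathfrak a$ such that the integral ideal $a\mathfrak a^{-1}$ has norm at most a constant $C_F$. Let $\Omega_0$ be the set of primes of $F$ dividing $p$ or a rational prime $\leq C_F$. Let $\Omega$ be the union of $\Omega_0$ and of the primes above $N$. Then $\Omega_0$ generates the class group of $F$. The group of $\Omega$-units is generated by the fixed group of $\Omega_0$-units and by the elements $a$ attached to the primes above $N$. So we can list the $\Omega$-units modulo $p$th powers, and their number is bounded.

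We argue by induction on $k$. An extension $\tilde L$ of degree $p^{k+1}$ as in the statement contains such an extension $L$ of degree $p^k$. Put $\Delta=\Gal(L/F)$, and write $\tilde L=L(\tilde y^{1/p})$. The $p$-group $\Delta$ fixes the class of $\tilde y$ in $L^{\times}/L^{\times p}$. So $g(\tilde y)=\tilde\xi_g^{\,p}\,\tilde y$ for some $\tilde\xi_g\in L^{\times}$ with $\tilde\xi_1=1$, and the coboundary $f$ of $\tilde\xi$ has values in $\mu_p$.

The number of pairs $(L,f)$ is bounded, and we treat each of them. Lemma \ref{lem_split} gives a cochain $\xi$ with coboundary $f$, if there is one. By Hilbert's Theorem 90, the linear equations $g(y)=\xi_g^p\,y$ have a solution $y\in L^{\times}$, which we compute. The same theorem, applied to $\tilde\xi/\xi$, shows that $\tilde y\in y\,F^{\times}L^{\times p}$.

The ideal $\mathfrak b=\sum_g\xi_g\OO_L$ satisfies $\xi_g\cdot g(\mathfrak b)=\mathfrak b$, so $y\mathfrak b^p$ is invariant under $\Delta$. Away from $Np$, it is therefore the extension of $\mathfrak a=y\mathfrak b^p\cap F$. Compute $a\in\mathfrak a$ as above. The valuations of $y/a$ outside $\Omega$ are divisible by $p$. The same is true of $\tilde y$, since $\tilde L/L$ is unramified there. Hence
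$$\tilde L=L\big((by/a)^{1/p}\big)\qquad\text{for some $\Omega$-unit }b\in F .$$
This gives a bounded list of candidates, all Galois over $F$ and unramified outside $\Omega$. We compute their rings of integers, and keep those of degree $p^{k+1}$ which are unramified outside $Np$. The total number of fast computations is bounded.
\end{proof}

\subsection{Enumerating the deformations}
We recall \cite[Theorem 1.5]{CE}. If $p$ is odd, let $\overline\rho:\Gal(\overline\Q/\Q)\to\GL_2(\F_p)$ be the sum of the cyclotomic and the trivial characters. If $p=2$, let it be the unipotent representation cutting out $\Q(\sqrt{-1})$. Fix a line of $\F_p^2$ which is not stable under $\overline\rho$.

Let $A$ be a finite local ring with residue field $\F_p$. Consider the pairs formed by a lift $\rho$ of $\overline\rho$ to $A$ and a lift of the line to a direct summand of $A^2$, such that:
\begin{itemize}
\item $\rho$ is unramified outside $Np$ and its determinant is the cyclotomic character;
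\item $\rho$ is finite flat at $p$;
\item a fixed inertia group at $N$ acts trivially on the line.
\end{itemize}
Up to strict equivalence, these pairs correspond to the $\Z_p$-algebra maps $\tT\to A$. The map attached to $\rho$ sends $T_\ell$ to the trace of the Frobenius at $\ell$, for $\ell\nmid Np$.

\begin{proof}[Proof of Theorem \ref{thm_algo}]
By \eqref{eq_W}, the ring $\tT/\tP^n$ is one of the finitely many non-zero quotients $A$ of $\Z_p[X]/(p,X)^n$. The representation $\overline\rho$ is trivial over $F$. So the restriction to $F$ of a lift $\rho$ to such a ring has for image a $p$-group of bounded order. By Proposition \ref{prop_fields} we can compute a field $L$ of bounded degree, Galois over $\Q$ and containing $\mu_{p^n}$, through whose Galois group all these deformations factor. We also compute $\OO_L$, the group $\Gal(L/\Q)$, an inertia group at $N$, and the decomposition group of a prime $\mathfrak p$ above $p$.

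For each $A$, we enumerate the lifts $\Gal(L/\Q)\to\GL_2(A)$ of $\overline\rho$ and the lifts of the line. Their number is bounded. The conditions on the determinant and at $N$ can be tested directly.

Flatness depends only on the pair formed by $L_{\mathfrak p}$ and the representation of $\Gal(L_{\mathfrak p}/\Q_p)$. Since $\Q_p$ has finitely many extensions of bounded degree, such pairs fall into finitely many isomorphism classes. By compactness, there is an integer $c$, depending only on $p$ and $n$, such that the class is determined by the finite ring $\OO_{L_{\mathfrak p}}/p^c$, the action of the decomposition group on it, and the representation. So flatness can be read in a finite table which does not depend on $N$.

We have now listed all the deformations. The algebra $\tT$ is generated by $T_\ell$ for a suitable $\ell\nmid Np$. So the map attached to $\rho$ is surjective if and only if the traces of $\rho$ generate $A$. Among the pairs $(A,\rho)$ with this property, choose one with $A$ as large as possible. It gives an isomorphism $\tT/\tP^n\to A$. The image of $T_\ell$ is found by decomposing $\ell$ in $\OO_L$ and taking the trace of a Frobenius element.

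Finally $\tT/p=\F_p[X]/(X^{g_p+1})$. Thus $g_p>n$ if and only if $\tT/(p,\tP^{n+2})$ has dimension $n+2$ over $\F_p$.
\end{proof}

\section{Table and examples}

The following two cases can be checked by hand. In the table, $\log$ is normalized by $\log(\gamma)=1$, and the values of $c(m)$ which are not listed are zero.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$N$&$p$&$D$&$\gamma$&$c(1),\dots,c(4)$&$\theta$&$j(o)$&$z_0,\dots,z_{g_p}$&$g_p$\\ \hline
$31$&$5$&$7$&$3$&$2,\ 2,\ 0,\ 1$&$\frac1{30}(1+3T_2)$&$23$&$\frac52,\ \frac56,\ \frac{17}{36}$&$2$\\ \hline
$41$&$2$&$3$&$6$&$2,\ 0,\ 4,\ 2$&$\frac1{10}(1-T_2)$&$0$&$\frac{10}3,\ 4,\ 6,\ 9$&$3$\\ \hline
\end{tabular}
\end{center}

The other supersingular invariants are $2,4$ for $N=31$, and $3,32,28$ for $N=41$. In these orders, the matrices of $K$ are
$$\frac16\begin{pmatrix}0&1\\1&3\end{pmatrix}\qquad\text{and}\qquad\frac15\begin{pmatrix}5&2&3\\2&2&1\\3&1&1\end{pmatrix}.$$

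For $N=31$ we have $z_2\equiv\frac16\Sigma_2\equiv2$ modulo $5$, and
$$Z(X)=\frac{180-30X-X^2}{2\,(36-18X-X^2)},\qquad A_2(X)=1+\frac{72-24X}{36-18X-X^2} .$$
The zeros of $Z$ are $\alpha=-15\pm9\sqrt5$. They give $A_2(\alpha)=\frac{1\pm\sqrt5}2$, which are the eigenvalues of $T_2$ on the newforms of level $31$.

For $N=41$, the value $g_2=3$ agrees with the formula of Calegari and Emerton, since $\Q(\sqrt{-41})$ has class number $8$.

\end{document}
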